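\documentclass{article}
\usepackage[leqno]{amsmath}
\usepackage{amssymb,amsthm}

\newcommand{\Zb}{\mathbb Z}
\newcommand{\Rb}{\mathbb R}
\newcommand{\om}{\omega}
\newcommand{\vr}{\varrho}
\newcommand{\te}{\theta}
\newcommand{\de}{\delta}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\Pv}{\mathbf P}
\newcommand{\Ev}{\mathbf E}
\newcommand{\Ph}{\widehat{\mathbf P}}
\newcommand{\Eh}{\widehat{\mathbf E}}
\newcommand{\muh}{\widehat\mu}
\newcommand{\Vv}{\mathbf{Var}}
\newcommand{\Cov}{\mathbf{Cov}}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Jc}{\mathcal J}
\newcommand{\Ec}{\mathcal E}
\newcommand{\rr}{\mathfrak r}
\newcommand{\ind}{\mathbf 1}
\newcommand{\di}{\,\mathrm d}
\newcommand{\fl}[1]{\lfloor #1\rfloor}
\newcommand{\ce}[1]{\lceil #1\rceil}

\newtheorem{tm}{Theorem}[section]
\newtheorem{pr}[tm]{Proposition}
\newtheorem{lm}[tm]{Lemma}
\numberwithin{equation}{section}

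\begin{document}
\title{Fluctuation bounds in bricklayers and zero range processes with general rates}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Bal\'azs, Komj\'athy and Sepp\"al\"ainen proved that the second class particle of the exponential bricklayers process deviates from the characteristic by $t^{2/3}$, in the sense of moments of order $1\le m<3$. We prove this for moments of every order, and for totally asymmetric bricklayers and zero range processes with any convex or concave rate function that is not affine. All central moments of the current across the characteristic are on the scale $t^{1/3}$. We then remove convexity at the price of logarithms. For a totally asymmetric zero range process with a general nondecreasing rate, the current variance is $t^{2/3}$ up to a power of $\log t$ at every density where the flux has nonzero curvature. The same holds for attractive bricklayers processes in a range of densities that contains zero.
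\end{abstract}

\section{Introduction}

Consider a one dimensional stochastic particle system with a single conserved quantity and hydrodynamic flux $\Hc$. KPZ universality predicts that, whenever $\Hc''(\vr)\ne0$, the current across a characteristic fluctuates on the scale $t^{1/3}$ and a second class particle on the scale $t^{2/3}$. For attractive deposition processes, Bal\'azs, Komj\'athy and Sepp\"al\"ainen \cite{BKS1} reduced these orders of magnitude to four properties:
\begin{enumerate}
\item the second class particles of a denser and of a sparser system can be kept in order;
\item the labels of these two particles among the discrepancies between the systems obey a tail bound;
\item $\Hc''(\vr)\ne0$;
\item ballistic excursions of a second class particle are unlikely.
\end{enumerate}
From these they obtain the moments of order $1\le m<3$ of the second class particle. Property 1 holds for all convex or concave rates \cite{B03,BKS1}. The obstacle is property 2. It was verified for the asymmetric simple exclusion process (ASEP), for concave zero range rates whose increments decay geometrically \cite{BKS1}, and for the exponential bricklayers process \cite{BKS2}. In the last case the proof of property 4 also depends on the exponential form of the rates. Both papers leave general convex and concave rates open.

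We show that property 2 is not needed, that property 4 is automatic, and that the restriction $m<3$ can be lifted. This is Theorem \ref{tm:convex}, which contains the main theorem of \cite{BKS2}. Theorem \ref{tm:general} dispenses with property 1 too, up to logarithmic factors. For zero range processes its only structural hypotheses are attractivity and $\Hc''(\vr)\ne0$.

The coupling approach to these exponents goes back to \cite{CG,BCS,BS10}. Limit distributions are known in exactly solvable cases, see for instance \cite{FS,IMS}, and Landon and Sosoe \cite{LS} obtained tail estimates for ASEP using microscopic concavity. Two results on models that are not solvable are close to ours. Landon, Noack and Sosoe \cite{LNS} found the order of the variance for interacting diffusions whose potential $U$ satisfies, among other conditions, $-U'''\ge cU''$. This is a uniform convexity condition of the kind used in \cite{BKS1,BKS2}. Quastel and Valk\'o \cite{QV1,QV2}, building on Sethuraman \cite{Se}, transferred the order of the diffusivity from simple to finite range exclusion by comparing resolvents. We know of no earlier proof of the exponent $1/3$ for zero range or bricklayers processes with general rates.

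Here is an outline of the argument. By property 1 the expected height is a convex function of the initial configuration. So, as in \cite{LNS}, its derivatives are bounded by difference quotients, and these concentrate. We deduce that the mean of the second class particle, \emph{conditioned on the initial configuration}, is close to the characteristic. Over successive time intervals the particle is therefore nearly a martingale, in the spirit of \cite{MW}. A martingale grows with exponent $1/2<2/3$, and the gap closes a recursion over time scales.

For general rates we merge blocks of $\ell$ sites, an operation known in queueing theory as Norton's theorem \cite{CHW}. The merged rates approximate the flux, so they are convex or concave at typical occupation numbers. We prove that merging changes current variances by at most a factor $16\ell$. This comparison is inspired by \cite{Se,QV1}, but it holds at each fixed time and between different state spaces. Taking $\ell$ of order $\log t$ gives Theorem \ref{tm:general}.

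The full conjecture remains open. We do not remove the logarithms from Theorem \ref{tm:general}, and for bricklayers with nonconvex rates that theorem does not cover all densities. We treat only totally asymmetric nearest neighbor dynamics, and we do not identify limit distributions.

Section \ref{sc:model} defines the processes and states the results. The upper and lower bounds of Theorem \ref{tm:convex} are proved in Sections \ref{sc:upper} and \ref{sc:lower}, and Theorem \ref{tm:general} in Section \ref{sc:general}. The Appendix constructs the dynamics and derives the covariance identities.

\section{The models, their properties and the results}\label{sc:model}

\subsection{The models}

A column of integer height $h_i$ stands over each interval $(i,i+1)$, and $h_0(0)=0$. We think of $\om_i=h_{i-1}-h_i$ as the number of particles at site $i$, and write $\de_i$ for a single particle at $i$. The values $\om_i$ lie in a set $I$, which is either $\Zb$ or a half-line $\{z_0,z_0+1,\dots\}$.

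Let $f$ be a nondecreasing, nonconstant function on $I$. It is positive, except that $f(z_0)=0$ in the half-line case. Let $\kappa\in\{0,1\}$, where $\kappa=1$ is allowed only if $I=\Zb$, and put $g(z)=\kappa/f(z+1)$. The moves are
\begin{equation}\label{eq:move}
h_i\to h_i+1,\quad \om\to\om-\de_i+\de_{i+1},\qquad\text{at rate }r_i=f(\om_i)+g(\om_{i+1}).
\end{equation}
The \emph{zero range process} has $\kappa=0$. The \emph{bricklayers process} has $\kappa=1$ and $f(z)f(1-z)=1$, so that $g(z)=f(-z)$. The model of \cite{BKS2} is the bricklayers process with $f(z)=e^{\beta(z-1/2)}$. We call the rates \emph{convex} if $f$ and $g$ are convex, and \emph{concave} if $\kappa=0$ and $f$ is concave. For bricklayers the first condition just says that $f$ is convex.

For $\inf f<e^\te<\sup f$, define the probability measure $\mu^\te$ on $I$ by
\begin{equation}\label{eq:mu}
f(z)\mu^\te(z)=e^\te\mu^\te(z-1).
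\end{equation}
It is log-concave, and the product measure with these marginals is stationary. Its mean $\vr$ is a smooth increasing function of $\te$, and we usually use $\vr$ as the parameter. The measures $\mu^\vr$ increase stochastically with $\vr$. Let $\sigma^2$ and $\chi$ be the second and third central moments of $\mu^\vr$. The symbols $\Pv^\vr,\Ev^\vr,\Vv^\vr,\Cov^\vr$ refer to the stationary process, and $\Pv_\om,\Ev_\om$ to the process started from $\om$.

\emph{Throughout, we assume that $f$ and $g$ have all moments under each $\mu^\te$}, as is done in \cite{BKS1}. This holds if $f(z)+g(z)\le Ce^{\beta|z|}$. By \eqref{eq:mu} we have $\Ev^\vr f(\om_0+1)^k=e^{-\te}\Ev^\vr f(\om_0)^{k+1}$, so
\[
\rr(z):=f(z+1)+g(z)
\]
has all moments too.

\subsection{The basic coupling}

Give each site $i$ three independent unit rate Poisson processes $N_i^R$, $N_i^L$, $N_i^+$ on $\Rb_+^2$, called clocks. A point $(s,v)$ of $N^R_i$ raises $h_i$ at time $s$ if $v\le f(\om_i)$. A point of $N_i^L$ raises $h_{i-1}$ if $v\le g(\om_i)$. Processes that use the same clocks are in \emph{basic coupling}. Since $f$ is nondecreasing and $g$ is nonincreasing, this coupling preserves both the order $\eta\le\om$ and the order of heights. The Appendix constructs the dynamics on a set of configurations that has full measure for every $\vr$ and is closed under changes at finitely many sites. All configurations below belong to this set.

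Given the process $\om(\cdot)$, we define a walk $Q_y(\cdot)$ started at $y$. When it is at site $i$, it steps
\begin{align*}
&\text{right at the points of $N_i^+$ with }v\le f(\om_i+1)-f(\om_i),\\
&\text{left at the points of $N_i^L$ with }v\le g(\om_i)-g(\om_i+1).
\end{align*}
Write $Q=Q_0$. A right step is a move of $\om+\de_{Q_y}$ alone, and a left step is a move of $\om$ alone. Comparing rates shows that $(\om(\cdot),\om(\cdot)+\de_{Q_y(\cdot)})$ has the law of a pair in basic coupling. Thus $Q_y$ is the \emph{second class particle}.

\begin{lm}[cf.\ \cite{B03,BKS1}]\label{lm:order}
$Q_y(t)$ is nondecreasing in $y$. It is nondecreasing in $\om(0)$ if the rates are convex, and nonincreasing in $\om(0)$ if they are concave.
\end{lm}
\begin{proof}
Walks at different sites never step simultaneously, so their order can change only when they share a site $i$. In a common environment they then move together. Suppose that the environments satisfy $\eta\le\om$ and the rates are convex. Then the threshold for a right step is at least as large in $\om$ as in $\eta$, and the threshold for a left step is at most as large. Hence the walk in $\eta$ cannot overtake the walk in $\om$. For concave rates there are no left steps, and the first inequality is reversed.
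\end{proof}

The height $h_x(t)$ is the net particle current across the segment from $(\frac12,0)$ to $(x+\frac12,t)$. Consequently
\begin{equation}\label{eq:add}
\text{adding $\de_y$ to $\om(0)$ changes $h_x(t)$, in law, by }\ind\{Q_y(t)>x\}-\ind\{y>0\}.
\end{equation}

\subsection{The flux and some exact identities}

By \eqref{eq:mu} the flux is $\Hc(\vr)=\Ev^\vr r_0=e^\te+\kappa e^{-\te}$, and
\begin{equation}\label{eq:meanh}
\Ev^\vr h_x(t)=t\Hc(\vr)-x\vr.
\end{equation}
The characteristic speed is $V^\vr=\Hc'(\vr)$. Since $\mathrm d\vr/\mathrm d\te=\sigma^2$ and $\mathrm d\sigma^2/\mathrm d\te=\chi$,
\begin{equation}\label{eq:curv}
\frac{\mathrm d^2}{\mathrm d\vr^2}\,e^{\pm\te}=e^{\pm\te}\sigma^{-6}(\sigma^2\mp\chi).
\end{equation}
If $f$ is not affine, then at every density $\Hc''>0$ for convex rates and $\Hc''<0$ for concave rates \cite[Appendix]{BKS1}.

Following \cite{BS07}, define the probability measure
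\[
\muh^\vr(y)=\sigma^{-2}\sum_{z>y}(z-\vr)\mu^\vr(z).
\]
Summation by parts gives
\begin{equation}\label{eq:deriv}
\frac{\mathrm d}{\mathrm d\vr}\Ev^\vr\vp(\om_0)=\sigma^{-2}\Cov^\vr(\vp(\om_0),\om_0)=\sum_z\muh^\vr(z)[\vp(z+1)-\vp(z)].
\end{equation}
We write $\Ph^\vr,\Eh^\vr$ when $\om_0(0)\sim\muh^\vr$ and the other sites are independent with law $\mu^\vr$. This is the initial condition used for the second class particle in \cite{BKS2}.

For fixed $x$ and $t$ put $J_j=h_{x+j}(t)-h_j(0)$. Then
\begin{align}
\Eh^\vr Q(t)&=V^\vr t,\label{eq:meanQ}\\
\Cov^\vr(J_0,J_j)&=\sigma^2\,\Eh^\vr\bigl(|Q(t)-x|-|j|\bigr)^+.\label{eq:cov}
\end{align}
In particular $\Vv^\vr h_x(t)=\sigma^2\Eh^\vr|Q(t)-x|$. This formula and \eqref{eq:meanQ} are due to \cite{BS07}. The Appendix proves both identities under our assumptions.

\subsection{Results}

\begin{tm}\label{tm:convex}
Let the rates be convex or concave, with $f$ not affine. For every density $\vr$ and every $m>0$ there is $C<\infty$ such that, for all large $t$ and with $x=\fl{V^\vr t}$,
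\begin{gather*}
C^{-1}t^{2m/3}\le\Eh^\vr|Q(t)-V^\vr t|^m\le Ct^{2m/3},\\
C^{-1}t^{m/3}\le\Ev^\vr|h_x(t)-\Ev^\vr h_x(t)|^m\le Ct^{m/3}.
\end{gather*}
\end{tm}

Affine rates describe independent particles, for which these exponents are wrong. The next theorem assumes no convexity of the rates.

\begin{tm}\label{tm:general}
Fix a density $\vr$. Suppose that either $\kappa=0$ and $\Hc''(\vr)\ne0$, or $\kappa=1$ and $|\chi|<\sigma^2$. There is $C<\infty$ such that, for all large $t$ and all $1\le m\le2$,
\begin{gather*}
(\log t)^{-C}t^{2m/3}\le\Eh^\vr|Q(t)-V^\vr t|^m\le(\log t)^Ct^{2m/3},\\
(\log t)^{-C}t^{2/3}\le\Vv^\vr h_{\fl{V^\vr t}}(t)\le(\log t)^Ct^{2/3}.
\end{gather*}
\end{tm}

By \eqref{eq:curv}, the condition $|\chi|<\sigma^2$ says that both terms of the flux have positive curvature. Every bricklayers process satisfies it near $\vr=0$, because $\mu^0$ is symmetric.

\subsection{Conventions}\label{sc:conv}

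Section \ref{sc:general} needs to know how the constants in Theorem \ref{tm:convex} depend on the model. Fix $p\ge12$, a density $\vr_0$, and a sufficiently large integer $k_0=k_0(p)$. Choose $\Lambda\ge2$ so that every $\vr$ in $\Jc=(\vr_0-\Lambda^{-1},\vr_0+\Lambda^{-1})$ is a density of the model and satisfies
\begin{equation}\label{eq:Lambda}
\sigma^2\ge\Lambda^{-1},\qquad\Lambda^{-1}\le|\Hc''(\vr)|\le\Lambda,\qquad\bigl\|\,|\om_0-\vr|+\rr(\om_0)\bigr\|_{k_0}\le\Lambda.
\end{equation}
\emph{Until the end of Section \ref{sc:lower}, every constant $C$ is at most $\Lambda^c$, where $c$ depends only on $p$.} Note that $\sigma^2\le\Lambda^2$ and $|V^\vr|\le\Lambda^2$.

We use three preliminary bounds. First, Lemma \ref{lm:local} in the Appendix gives, under $\Pv^\vr$,
\begin{equation}\label{eq:apriori}
\|Q(t)-V^\vr t\|_{8p}\le Ct^{7/6},\qquad t\ge1.
\end{equation}
Second,
\begin{equation}\label{eq:RN}
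\muh^\vr(y)/\mu^\vr(y)\le C(1+|y-\vr|).
\end{equation}
To see this, let $z_*$ be a mode of $\mu=\mu^\vr$. Chebyshev's inequality gives $\mu(z_*)\ge1/C$, and hence $|z_*-\vr|\le C$. For $y\ge z_*$ and $k\ge0$, log-concavity gives $\mu(y+k)/\mu(y)\le\mu(z_*+k)/\mu(z_*)$. Therefore
\[
\sigma^2\muh(y)/\mu(y)\le\bigl(|y-\vr|+\Ev^\vr|\om_0-z_*|\bigr)/\mu(z_*).
\]
For $y<z_*$, argue in the same way from $\sigma^2\muh(y)=\sum_{z\le y}(\vr-z)\mu(z)$.

Third, martingale differences $d_k$ satisfy \cite{Rio}
\begin{equation}\label{eq:mart}
\Bigl\|\sum_kd_k\Bigr\|_p^2\le(p-1)\sum_k\|d_k\|_p^2.
\end{equation}

Sections \ref{sc:upper} and \ref{sc:lower} are written for convex rates. In the concave case apply them to the mirror image $h'_i=-h_{-i}$, $\om'_i=\om_{1-i}$, whose flux is $-\Hc$. Its second class particle is nondecreasing in the configuration, and \eqref{eq:add}, \eqref{eq:meanh}, \eqref{eq:meanQ} and \eqref{eq:cov} keep their form. The direction of the jumps is never used.

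\section{Proof of the upper bound}\label{sc:upper}

Define
\[
a(\vr,t)=\|Q(t)-V^\vr t\|_p,\qquad b(\vr,t)=\|\Ev_{\om(0)}Q(t)-V^\vr t\|_p,
\]
both under $\Pv^\vr$.

\begin{pr}\label{pr:upper}
For $|\vr-\vr_0|\le1/(2\Lambda)$ and $t\ge1$ we have $a(\vr,t)\le Ct^{2/3}$.
\end{pr}

We first bound $b$ by a small multiple of $a$, and then bound $a$ at a later time in terms of $a$ and $b$.

\subsection{The conditional mean of the second class particle}

Fix $t\ge1$ and set
\[
\Phi_x(\om)=\Ev_\om h_x(t),\qquad u_{y,x}(\om)=\Pv_\om\{Q_y(t)>x\}.
\]
By \eqref{eq:add} and Lemma \ref{lm:order},
\begin{equation}\label{eq:Phi}
\Phi_x(\om+\de_y)-\Phi_x(\om)=u_{y,x}(\om)-\ind\{y>0\},
\end{equation}
and $u_{y,x}(\om)$ is nondecreasing in both $y$ and $\om$.

\begin{lm}\label{lm:conc}
Let $\xi$ have independent coordinates with laws $\mu^{\vr_i}$, where $\vr_i\in[\vr_-,\vr_+]\subset\Jc$ and all but finitely many $\vr_i$ are equal. Suppose that $s\ge1$ and $\|Q(t)-x\|_p\le s$ under both $\Pv^{\vr_-}$ and $\Pv^{\vr_+}$. Then
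\[
\|\Phi_x(\xi)-\Ev\Phi_x(\xi)\|_p\le C\sqrt s.
\]
\end{lm}
\begin{proof}
Let $\xi^y$ be $\xi$ with coordinate $y$ resampled, and put $\Delta_y=\Phi_x(\xi)-\Phi_x(\xi^y)$. For $y\le0$, \eqref{eq:Phi} and monotonicity give
\[
|\Delta_y|\le|\xi_y-\xi^y_y|\,\bigl(u_{y,x}(\xi)+u_{y,x}(\xi^y)\bigr).
\]
Monotonicity also gives
\[
\Ev u_{y,x}(\xi)\le\Pv^{\vr_+}\{Q(t)-x>|y|\}\le1\wedge(s/|y|)^p.
\]
Since $0\le u\le1$, H\"older's inequality with exponents $3p$ and $3p/2$ yields
\[
\|\Delta_y\|_p\le C\bigl(1\wedge(s/|y|)^{2/3}\bigr).
\]
For $y>0$ the same bound follows by using $1-u$ and $\vr_-$. Now reveal the coordinates one at a time. The resulting martingale differences are conditional expectations of the $\Delta_y$, and $\sum_y\|\Delta_y\|_p^2\le Cs$. Apply \eqref{eq:mart}.
\end{proof}

\begin{lm}\label{lm:b}
Let $0<\de\le1/4$ and $[\vr-\ve_0,\vr+\ve_0]\subset\Jc$. Suppose that $A\ge t^{2/3}\vee\de^{-1}$ and that $a(\cdot,t)\le A$ on this interval. Then
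\[
b(\vr,t)\le C\de A+C\de^{-6}\ve_0^{-2}t^{2/3}.
\]
\end{lm}
\begin{proof}
Write $V=V^\vr$, $Q=Q(t)$ and $W=A/\de$, and let $\om$ have the stationary law. To each $x\in\Zb$ associate
\[
s=W\vee|x-Vt|,\qquad R=\ce{\de^2s},\qquad\ve=\ve_0\wedge\frac R{\Lambda t}.
\]
Then $\de^2s\le R\le2\de^2s$. For $|\vr'-\vr|\le\ve$ we have $|V^{\vr'}-V|t\le R$, and hence $\|Q-x\|_p\le3s$ under $\Pv^{\vr'}$.

\emph{Step 1: a bound on $u_{0,x}(\om)$.} Raise the density to $\vr+\ve$ on the sites $1,\dots,R$, using a monotone coupling independently at each site. Call the result $\xi\ge\om$. The number $n$ of added particles has mean $\ve R$. Adding them one at a time, \eqref{eq:Phi} and monotonicity give
\[
\Psi:=\Phi_x(\xi)-\Phi_x(\om)+n\ge n\,u_{0,x}(\om).
\]
To estimate $\Ev\Psi$, let the density $\vr'$ on $\{1,\dots,R\}$ run from $\vr$ to $\vr+\ve$, and differentiate using \eqref{eq:deriv}. Site $y$ contributes the mean of $u_{y,x}$ in an environment with law $\muh^{\vr'}$ at $y$ and densities at most $\vr'$ elsewhere. By monotonicity this mean is at most $\Ph^{\vr'}\{Q+R>x\}$. Therefore $u_{0,x}(\om)\le\bar u_x+e_x$, where
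\[
\bar u_x=\frac1\ve\int_\vr^{\vr+\ve}\Ph^{\vr'}\{Q+R>x\}\di\vr',\qquad e_x=\frac{|\Psi-\Ev\Psi|+|n-\Ev n|}{\ve R}.
\]
Apply Lemma \ref{lm:conc} to $\xi$ and to $\om$, and \eqref{eq:mart} to $n$. This gives
\begin{equation}\label{eq:ex}
\|e_x\|_p\le\frac{C\sqrt s}{\ve R}\le C\de^{-4}ts^{-3/2}+C\de^{-2}\ve_0^{-1}s^{-1/2}.
\end{equation}

\emph{Step 2: summation over $x$.} Put $x_0=\ce{Vt-W}$ and $T=W\vee t^{4/3}$. Since $Q\le x_0+\sum_{x\ge x_0}\ind\{Q>x\}$,
\begin{equation}\label{eq:qsum}
\Ev_\om Q\le x_0+\sum_{x\ge x_0}\bar u_x+\sum_{x_0\le x\le Vt+T}e_x+\Ev_\om(Q-Vt-T)^+.
\end{equation}
The last term has $L^p$ norm at most $C$, because \eqref{eq:apriori} gives
\[
\Ev^\vr\bigl[((Q-Vt-T)^+)^p\bigr]\le T^{-7p}\,\Ev^\vr|Q-Vt|^{8p}\le C.
\]
By \eqref{eq:ex}, the sum of the $e_x$ has $L^p$ norm at most
\[
C\de^{-4}tW^{-1/2}+C\de^{-2}\ve_0^{-1}\bigl(\sqrt W+t^{2/3}\bigr)\le C\de A+C\de^{-6}\ve_0^{-2}t^{2/3}.
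\]
Here we used $W\ge t^{2/3}$ and $\de^{-2}\ve_0^{-1}\sqrt W\le\de^2W+\de^{-6}\ve_0^{-2}$.

It remains to sum the $\bar u_x$. By \eqref{eq:RN} and the Cauchy--Schwarz inequality, $\Eh^{\vr'}(Q-V^{\vr'}t)^2\le CA^2$. For $x>Vt+W$ we have $2R\le s/4$, so $\bar u_x\le CA^2/s^2$. These terms add up to at most $CA^2/W=C\de A$.

For $|x-Vt|\le W$ the parameters $R$ and $\ve$ do not depend on $x$, and $R\le2\de A$. With this $R$, identity \eqref{eq:meanQ} gives
\begin{align*}
x_0+\sum_{x\ge x_0}\Ph^{\vr'}\{Q+R>x\}&=V^{\vr'}t+R+\Eh^{\vr'}(x_0-R-Q)^+\\
&\le Vt+2R+1+\Eh^{\vr'}\bigl(|Q-V^{\vr'}t|-W\bigr)^+\\
&\le Vt+C\de A.
\end{align*}
Average this over $\vr'$ and substitute into \eqref{eq:qsum}. We obtain the claimed bound for $\|(\Ev_\om Q-Vt)^+\|_p$.

\emph{Step 3: the negative part.} Lower the density to $\vr-\ve$ on the sites $-R,\dots,-1$, removing $n$ particles. Now $\Phi_x(\om)-\Phi_x(\xi)\le n\,u_{0,x}(\om)$, and the argument of Step 1 gives
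\[
1-u_{0,x}(\om)\le\frac1\ve\int_{\vr-\ve}^\vr\Ph^{\vr'}\{Q-R\le x\}\di\vr'+e_x',
\]
where $e'_x$ satisfies \eqref{eq:ex}. Repeat Step 2, starting from $Q\ge x_1-\sum_{x<x_1}\ind\{Q\le x\}$ with $x_1=\fl{Vt+W}$.
\end{proof}

\subsection{A recursion over time scales}

The environment seen from the second class particle is not stationary. The next lemma uses the ordering of the walks to get around this, at a cost that is small when $p$ is large.

\begin{lm}\label{lm:start}
Let $(D_y)_{y\in\Zb}$ be identically distributed random variables such that $y+D_y$ is nondecreasing in $y$. For any integer valued random variable $Y$, any $c\in\Rb$ and any integer $K\ge1$,
\[
\|D_Y\|_p\le\frac2K\|Y-c\|_p+2(2K)^{1/p}\|D_0\|_p.
\]
\end{lm}
\begin{proof}
Fix $w>0$ and cut $[c-Kw,c+Kw]$ into $2K$ intervals of length $w$. If $Y$ lies in one of them, and $y^-$, $y^+$ are its smallest and largest integers, then $D_{y^-}-w\le D_Y\le D_{y^+}+w$. Hence
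\[
\Pv\{|D_Y|>2w\}\le\Pv\{|Y-c|>Kw\}+2K\,\Pv\{|D_0|>w\}.
\]
Integrate against $pw^{p-1}\di w$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:upper}]
Fix $\vr\in\Jc$, $t\ge1$ and an integer $M\ge p$. Work under $\Pv^\vr$, and abbreviate $V=V^\vr$, $a=a(\vr,t)$, $b=b(\vr,t)$.

Start a second class particle from site $y$ at time $kt$. Let $y+Vt+D_{k,y}$ be its position at time $(k+1)t$, and let $B_{k,y}$ be the conditional mean of $D_{k,y}$ given the history up to time $kt$. By stationarity, $\|D_{k,y}\|_p=a$ and $\|B_{k,y}\|_p=b$. For fixed $k$, both families satisfy the hypothesis of Lemma \ref{lm:start}. With $Y_k=Q(kt)$,
\[
Q(jt)-jVt=\sum_{k<j}\bigl(D_{k,Y_k}-B_{k,Y_k}\bigr)+\sum_{k<j}B_{k,Y_k},
\]
and the first sum is a martingale in $j$.

Let $a^*=\max_{j\le M}a(\vr,jt)$, which is finite by \eqref{eq:apriori}. Use \eqref{eq:mart}, and then Lemma \ref{lm:start} with $c=kVt$ and $K=12M$:
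\[
a^*\le2\sqrt{pM}\Bigl(\frac{a^*}{6M}+2(24M)^{1/p}a\Bigr)+M\Bigl(\frac{a^*}{6M}+2(24M)^{1/p}b\Bigr).
\]
The coefficient of $a^*$ on the right is at most $1/2$. Since $1/2+1/p<2/3$, we can fix $M=M(p)$ so large that
\begin{equation}\label{eq:rec}
a(\vr,Mt)\le\tfrac14M^{2/3}a(\vr,t)+M^2b(\vr,t).
\end{equation}

Let $d(\vr)$ be the distance from $\vr$ to the complement of $\Jc$, and set
\[
\alpha(t)=t^{-2/3}\sup_{\vr\in\Jc}d(\vr)^2a(\vr,t).
\]
Lemma \ref{lm:b} applies with $\ve_0=d(\vr)/2$ and $A=4d(\vr)^{-2}(\alpha(t)+\de^{-1})t^{2/3}$. Together with \eqref{eq:rec} it gives
\[
\alpha(Mt)\le\bigl(\tfrac14+C\de\bigr)\alpha(t)+C\de^{-6}.
\]
Choose $\de=1/(4C)$ to get $\alpha(Mt)\le\frac12\alpha(t)+C$. By \eqref{eq:apriori}, $\alpha\le C$ on $[1,M]$. Hence $\alpha\le C$ on $[1,\infty)$.
\end{proof}

\section{Proof of the lower bound}\label{sc:lower}

We use a change of measure, as in \cite{BCS,BKS1}. The influence of distant sites is controlled by Lemma \ref{lm:order} and the upper bound.

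\begin{pr}\label{pr:lower}
For $\vr=\vr_0$ and $t\ge C$ we have $\Eh^\vr|Q(t)-V^\vr t|\ge t^{2/3}/C$.
\end{pr}
\begin{proof}
Put $x=\fl{V^\vr t}$, $W=\ce{Kt^{2/3}}$ and $\ve=\Lambda^{-2}W^{-1/2}$, with $K\ge1$ to be chosen. For $t\ge C$, all densities used below are within $1/(2\Lambda)$ of $\vr$. By \eqref{eq:meanh} and $\Hc''\ge1/\Lambda$,
\begin{equation}\label{eq:gain}
\Ev^{\vr+\ve}h_x(t)-\Ev^\vr h_x(t)\ge\frac{t\ve^2}{2\Lambda}.
\end{equation}
Let $\xi^n$ have density $\vr+\ve$ on $[-n,n]$ and density $\vr$ elsewhere. Lemma \ref{lm:local} shows that $\Ev\Phi_x(\xi^n)\to\Ev^{\vr+\ve}h_x(t)$ as $n\to\infty$.

We pass from $\xi^W$ to $\xi^n$ by differentiating in the density of the sites $W<|y|\le n$. By \eqref{eq:Phi}, the sites $y>W$ contribute nonpositive terms. By \eqref{eq:deriv}, \eqref{eq:RN}, the Cauchy--Schwarz inequality and monotonicity, a site $y<-W$ contributes at most
\[
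C\,\Pv^{\vr+\ve}\{Q(t)-x>|y|\}^{1/2}\le Ct^{4/3}y^{-2}.
\]
The last step uses $\|Q(t)-x\|_4\le Ct^{2/3}$ under $\Pv^{\vr+\ve}$, which follows from Proposition \ref{pr:upper} and $\ve\le t^{-1/3}$. Thus
\begin{equation}\label{eq:loss}
\Ev^{\vr+\ve}h_x(t)-\Ev\Phi_x(\xi^W)\le C_1\ve t^{4/3}/W,
\end{equation}
where $C_1$ does not depend on $K$. Take $K=(4C_1\Lambda^3)^2$. Then the right side of \eqref{eq:loss} is at most half that of \eqref{eq:gain}, and so
\[
\Ev\Phi_x(\xi^W)-\Ev^\vr h_x(t)\ge\frac{t\ve^2}{4\Lambda}\ge t^{1/3}/C.
\]

Let $\psi(\te)$ be the logarithm of the normalizing constant of $\mu^\te$, so that $\psi''=\sigma^2\le\Lambda^2$. Let $\Delta=\te(\vr+\ve)-\te(\vr)\le\Lambda\ve$. The density of the law of $\xi^W$ with respect to the stationary law has second moment
\[
\exp\bigl\{(2W+1)[\psi(\te+2\Delta)-2\psi(\te+\Delta)+\psi(\te)]\bigr\}\le e^3.
\]
By the Cauchy--Schwarz inequality, $\Vv^\vr h_x(t)\ge t^{2/3}/C$. Now apply \eqref{eq:cov}.
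\end{proof}

\begin{proof}[Proof of Theorem \ref{tm:convex}]
Take $\vr_0=\vr$. Proposition \ref{pr:upper} with $p\ge2m$, together with \eqref{eq:RN}, gives the upper bound for $Q$.

For the height, let $\widetilde J=h_x(t)-\Ev^\vr h_x(t)$, let $k\ge2$ be an integer, and take $p\ge4k$. Use \eqref{eq:stein} from the Appendix with $j=\infty$ and $\vp(J_0)=\widetilde J^{2k-1}$. By H\"older's inequality and \eqref{eq:RN},
\begin{align*}
\Ev^\vr\widetilde J^{2k}&\le C\bigl(1+\|\widetilde J\|_{2k}\bigr)^{2k-2}\sum_{y\in\Zb}\Pv^\vr\{|Q(t)-x|\ge|y|\}^{1/(2k)}\\
&\le C\bigl(1+\|\widetilde J\|_{2k}\bigr)^{2k-2}t^{2/3}.
\end{align*}
Hence $\|\widetilde J\|_{2k}\le Ct^{1/3}$.

Proposition \ref{pr:lower} and \eqref{eq:cov} give the lower bounds for the first moment of $|Q(t)-V^\vr t|$ and the second moment of $\widetilde J$. Since the higher moments obey matching upper bounds, H\"older's inequality extends the lower bounds to every $m>0$.
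\end{proof}

\section{Rates without convexity}\label{sc:general}

\subsection{Merging sites}

Fix $\ell\ge2$. Let $\nu_n$ be the stationary law of $(\om_1,\dots,\om_\ell)$ conditioned on having sum $n$. Define
\[
f_\ell(n)=\nu_n[f(\om_1)],\qquad g_\ell(n)=\nu_n[g(\om_1)].
\]
If $\mu^{*\ell}$ denotes the $\ell$-fold convolution of $\mu^\te$, then \eqref{eq:mu} gives
\begin{equation}\label{eq:fl}
f_\ell(n)=e^\te\frac{\mu^{*\ell}(n-1)}{\mu^{*\ell}(n)},\qquad g_\ell(n)=\frac\kappa{f_\ell(n+1)}.
\end{equation}
The laws $\nu_{n-1}$ and $\nu_n$ can be coupled so that the two configurations differ by one added particle. Indeed, they are the limit laws of our process on a ring of $\ell$ sites, and the basic coupling preserves order. (This is also a case of Efron's theorem \cite{Ef}.) In particular $f_\ell$ is nondecreasing.

Thus $f_\ell$ and $g_\ell$ define a process of the type \eqref{eq:move}, with stationary marginal $\mu^{*\ell}$ at parameter $\te$. We call it the \emph{merged process}. By Jensen's inequality, each moment of its rates is bounded uniformly in $\ell$.

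Write $\nabla_iF$ for the change in a function $F$ under the move \eqref{eq:move}.

\begin{lm}\label{lm:block}
If $F(\om_1,\dots,\om_\ell)$ has bounded gradients, then
\begin{align*}
\Cov_{\nu_n}(F,f(\om_\ell))^2&\le\ell f_\ell(n)\sum_{i=1}^{\ell-1}\nu_n\bigl[f(\om_i)(\nabla_iF)^2\bigr],\\
\Cov_{\nu_n}(F,g(\om_1))^2&\le\ell g_\ell(n)\sum_{i=1}^{\ell-1}\nu_n\bigl[g(\om_{i+1})(\nabla_iF)^2\bigr].
\end{align*}
\end{lm}
\begin{proof}
We may assume $f_\ell(n)>0$. By \eqref{eq:mu},
\[
\nu_n[f(\om_i)G]=f_\ell(n)\,\nu_{n-1}[G(\cdot+\de_i)]
\]
for any integrable $G$. Take $\eta\sim\nu_{n-1}$ and a random site $Y$ such that $\eta+\de_Y\sim\nu_n$. The first covariance equals $f_\ell(n)\Ev[F(\eta+\de_\ell)-F(\eta+\de_Y)]$. Its absolute value is therefore at most
\[
f_\ell(n)\sum_{i=1}^{\ell-1}\Ev|F(\eta+\de_{i+1})-F(\eta+\de_i)|.
\]
Square this, apply the Cauchy--Schwarz inequality, and use the identity again with $G=(\nabla_iF)^2$. The second bound follows in the same way from
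\[
\nu_n[g(\om_i)G]=g_\ell(n)\,\nu_{n+1}[G(\cdot-\de_i)].\qedhere
\]
\end{proof}

Let $\bar h$ be the height of the stationary merged process. For $x\in\Zb$ and $M\ge1$ define
\begin{equation}\label{eq:X}
X=\sum_{j=0}^{M-1}\bigl(h_{\ell(x+j)}(t)-h_{\ell j}(0)\bigr),\qquad\bar X=\sum_{j=0}^{M-1}\bigl(\bar h_{x+j}(t)-\bar h_j(0)\bigr).
\end{equation}

\begin{pr}\label{pr:compare}
For all $t$, $x$ and $M$,
\[
(16\ell)^{-1}\Vv\bar X\le\Vv X\le16\ell\,\Vv\bar X.
\]
\end{pr}
\begin{proof}
By Lemma \ref{lm:local} it suffices to work on a long ring whose length is a multiple of $\ell$. Let $n_j=h_{\ell(j-1)}-h_{\ell j}$ be the number of particles in block $j$. Regard functions of $\bar h$ as functions of $h$ through $\bar h_j=h_{\ell j}$. The generators are then
\[
L=\sum_ir_i\nabla_i,\qquad\bar L=\sum_j\bigl(f_\ell(n_j)+g_\ell(n_{j+1})\bigr)\nabla_{\ell j}.
\]
Let $\Ec(F)=\frac12\sum_i\Ev^\vr[r_i(\nabla_iF)^2]$. On functions of $\bar h$ this is also the Dirichlet form of $\bar L$.

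Let $U_s(h)$ be the expectation of $\sum_{j<M}h_{\ell(x+j)}(s)$ for the process started from the heights $h$. Let $\bar U_s$ be the corresponding function for the merged process. The order of heights is preserved, so all gradients of $U_s$ and $\bar U_s$ lie in $[0,M]$. With $\Theta=\sum_{j<M}h_{\ell j}$, the differences $U_s-\Theta$ and $\bar U_s-\Theta$ depend only on $\om$ and have all moments. Since the rates have all moments as well, the backward equations $\partial_sU_s=LU_s$ and $\partial_s\bar U_s=\bar L\bar U_s$ hold in $L^2$.

The martingale $U_{t-s}(h(s))$ gives
\begin{equation}\label{eq:energy}
v:=\Vv X=\Vv(U_t-\Theta)+2\int_0^t\Ec(U_s)\di s.
\end{equation}
The same formula holds for $\bar v:=\Vv\bar X$ with $\bar U$ in place of $U$.

Put $D_s=U_s-\bar U_s$, so that $D_0=0$. Then
\begin{equation}\label{eq:dD}
\frac{\mathrm d}{\mathrm ds}\Ev D_s^2+2\Ec(D_s)=2\Ev\bigl[D_s(L-\bar L)\bar U_s\bigr],
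\end{equation}
where
\[
(L-\bar L)\bar U_s=\sum_j\bigl[f(\om_{\ell j})-f_\ell(n_j)+g(\om_{\ell j+1})-g_\ell(n_{j+1})\bigr]\nabla_{\ell j}\bar U_s.
\]
For the $f$ term with index $j$, condition on $n_j$ and on the configuration outside block $j$. For the $g$ term do the same with block $j+1$. Under this conditioning $\nabla_{\ell j}\bar U_s$ is constant, and Lemma \ref{lm:block} applies to $D_s$. Inside a block we have $\nabla_iD_s=\nabla_iU_s$. The Cauchy--Schwarz inequality, applied to the sum of all these terms, gives
\[
\bigl|\Ev[D_s(L-\bar L)\bar U_s]\bigr|\le2\sqrt{\ell\,\Ec(U_s)\Ec(\bar U_s)}.
\]
The right side of \eqref{eq:energy} is a squared seminorm. Its triangle inequality and \eqref{eq:dD} now yield
\[
(\sqrt v-\sqrt{\bar v})^2\le\Ev D_t^2+2\int_0^t\Ec(D_s)\di s\le2\sqrt{\ell v\bar v}.
\]
Thus $v+\bar v\le4\sqrt{\ell v\bar v}$, which implies both inequalities.
\end{proof}

\subsection{Convexity of the merged rates}

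From now on assume the hypotheses of Theorem \ref{tm:general}, fix $\te=\te(\vr)$, and take $p=12$. Constants may depend on the original model and on $\vr$, but not on $\ell$ or $t$.

\begin{lm}\label{lm:star}
There is $c>0$ such that, for all large $\ell$, there is a model with convex or concave rates $f_*,g_*$ with the following properties. Quantities marked $*$ refer to this model at parameter $\te$.
\begin{enumerate}
\item[\rm(a)] $f_*=f_\ell$ and $g_*=g_\ell$ on an interval $\mathcal W$. Both $\mu_*$ and $\mu^{*\ell}$ give mass at most $e^{-c\ell}$ to the complement of $\mathcal W$, and their total variation distance is at most $e^{-c\ell}$.
\item[\rm(b)] $|V_*-V^\vr/\ell|\le e^{-c\ell}$, and \eqref{eq:Lambda} holds around the density $\vr_*$ with $\Lambda=\ell^3$.
\end{enumerate}
\end{lm}
\begin{proof}
For $w=n/\ell$ near $\vr$, the local limit expansion at the mean \cite[Chapter VII]{Pe} reads
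\[
(\mu^w)^{*\ell}(n)=\frac1{\sqrt{2\pi\ell\sigma^2(w)}}\Bigl(1+\frac{c_1(w)}\ell+\frac{c_2(w)}{\ell^2}+O(\ell^{-3})\Bigr).
\]
Here $c_1,c_2$ are smooth and the error is uniform in $w$. Indeed, the expansion is Laplace's method for the Fourier inversion integral. The characteristic functions are jointly analytic, and are bounded in modulus by $e^{-c\zeta^2}$ for $\zeta\in[-\pi,\pi]$, uniformly for $w$ near $\vr$.

Let $\mathcal I(w)=w\te(w)-\psi(\te(w))$, with $\psi$ as in Section \ref{sc:lower}, so that $\mathcal I'(w)=\te(w)$. Undoing the exponential tilt in \eqref{eq:fl} gives
\[
f_\ell(n)=e^{\ell[\mathcal I(w)-\mathcal I(w-1/\ell)]}\,\frac{(\mu^{w-1/\ell})^{*\ell}(n-1)}{(\mu^w)^{*\ell}(n)}.
\]
Hence, with smooth functions $b_1^\pm,b_2^\pm$,
\begin{equation}\label{eq:expand}
f_\ell(n)^{\pm1}=e^{\pm\te(w)}+b_1^\pm(w)\ell^{-1}+b_2^\pm(w)\ell^{-2}+O(\ell^{-3}).
\end{equation}
The second difference of \eqref{eq:expand} in $n$ is $\ell^{-2}(e^{\pm\te})''(w)+O(\ell^{-3})$, and its first difference has order $1/\ell$. Let $n_\pm=\fl{(\vr\pm\eta)\ell}$ for a small fixed $\eta>0$. By \eqref{eq:curv} and our hypotheses, on $[n_-,n_+]$ the function $f_\ell$ is convex or concave if $\kappa=0$. If $\kappa=1$, both $f_\ell$ and $1/f_\ell$ are convex there.

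Set $f_*=f_\ell$ on $[n_-,n_+]$, $g_*(n)=\kappa/f_*(n+1)$, and $\mathcal W=[n_-,n_+-1]$. We extend $f_*$ as follows.

In the convex cases, continue $f_*$ to all of $\Zb$ by the geometric progressions through its two outermost values on each side. Three consecutive terms of a geometric progression form a convex sequence, and so do their reciprocals. The resulting rates are therefore convex.

In the concave case, continue $f_*$ linearly. Stop on the left at the last integer where the continuation is nonnegative, and lower the value there to zero. This preserves concavity.

Now let $\te'$ range over a sufficiently small fixed neighborhood of $\te$. By \eqref{eq:mu}, the laws $\mu_*^{\te'}$ and $(\mu^{\te'})^{*\ell}$ are proportional on $[n_-,n_+]$. By Cram\'er's bound, the endpoints $n_\pm$ carry an exponentially small fraction of the mass of this interval. Beyond the endpoints both laws decay geometrically at a rate independent of $\ell$, by \eqref{eq:expand} and the monotonicity of $f_*$ and $f_\ell$. This proves (a). It also shows that any fixed moment of the two laws differs by $O(e^{-c\ell})$.

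The flux is the same function of $\te'$ in both models. Up to errors $O(e^{-c\ell})$, the variance, the characteristic speed and the curvature of the new model are therefore $\ell\sigma^2$, $V/\ell$ and $\Hc''/\ell^2$, evaluated at $\te'$. Finally $\rr_*(n)\le Ce^{C|n-\ell\vr|/\ell}$, so each moment of $\rr_*$ is bounded in $\ell$. These facts give (b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{tm:general}]
Take $\ell=\ce{C_0\log t}$ with $C_0$ large, $x=\fl{V^\vr t/\ell}$, and $M\le\ce{t^2}$. Define $X_*$ like $\bar X$ in \eqref{eq:X}, using the model of Lemma \ref{lm:star}.

We first compare $X_*$ with $\bar X$. Put $n=\ce{t^3}$ and run the two processes with the same clocks. By Lemma \ref{lm:star}(a) and \eqref{eq:visit}, outside an event of probability $Cnte^{-c\ell/2}$ they can be made to start from the same values on $[-n,n]$ and to take values in $\mathcal W$ there up to time $t$. They then follow the same rules on $[-n,n]$. The proof of Lemma \ref{lm:local}(a) shows that $\Pv\{X_*\ne\bar X\}\le t^{-20}$ for large $t$. Both variables have $L^4$ norm at most $t^4$, by Lemma \ref{lm:local}(b). Hence $\|X_*-\bar X\|_2\le1$, and Proposition \ref{pr:compare} gives
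\begin{equation}\label{eq:final}
\Vv X\le C\ell(\Vv X_*+1),\qquad\Vv X_*\le C\ell\,\Vv X+2.
\end{equation}

We have $|x-V_*t|\le2$, and the constants in Propositions \ref{pr:upper} and \ref{pr:lower} are at most powers of $\Lambda=\ell^3$. Together with \eqref{eq:RN}, these propositions give
\[
\Eh_*|Q_*(t)-x|\ge\ell^{-C}t^{2/3},\qquad\Eh_*(Q_*(t)-x)^2\le\ell^Ct^{4/3}.
\]

Put $Y=Q(t)-\ell x$ and take $M=1$. By \eqref{eq:cov} and \eqref{eq:final},
\[
\ell^{-C}t^{2/3}\le\Eh^\vr|Y|\le\ell^Ct^{2/3}.
\]
Since $|\ell x-V^\vr t|\le\ell$, this proves the case $m=1$. By \eqref{eq:cov} it also proves the bounds on the current variance.

Now take $M=\ce{t^2}$. For integers $q$ we have $\sum_{j\in\Zb}(|q|-|j|)^+=q^2$, so \eqref{eq:cov} gives $\Vv X_*\le M\ell^Ct^{4/3}$. On the other hand,
\[
\Vv X=\sigma^2\sum_{0\le j,j'<M}\Eh^\vr\bigl(|Y|-\ell|j-j'|\bigr)^+\ge\frac{\sigma^2M}{8\ell}\,\Eh^\vr[Y^2;|Y|\le M].
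\]
For the inequality, keep only the pairs with $j\le M/2$ and $0\le j'-j\le|Y|/(2\ell)$. Lemma \ref{lm:local}(b) and \eqref{eq:RN}, neither of which uses convexity, give $\Eh^\vr[Y^2;|Y|>M]\le C$. By \eqref{eq:final}, $\Eh^\vr Y^2\le\ell^Ct^{4/3}$. Jensen's inequality now gives both bounds for all $1\le m\le2$.
\end{proof}

If the merged rates are convex or concave everywhere for one fixed $\ell$, we may take $f_*=f_\ell$ in this proof. Theorem \ref{tm:general} then holds with constants in place of the logarithms.

\appendix
\section{Construction and covariance identities}

\subsection{The infinite system as a limit of rings}

On a finite ring the process is a countable Markov chain. By \eqref{eq:mu}, reversing the rates with respect to the product measure gives a move from $i+1$ to $i$ at rate $f(\om_{i+1})+g(\om_i)$. These rates have the same total as the original ones, and this total is integrable. So the product measure is invariant, there is no explosion, and the time reversal of the stationary process has the law of its mirror image.

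Call a process \emph{regular} if it is adapted to the clocks and follows them, on $\Zb$ or on a ring, and if it is either stationary with product marginals or lies sitewise between two such processes.

\begin{lm}\label{lm:local}
Fix $k$, and let $t\ge1$ and $n\ge t^{7/6}$. Each of the following fails with probability at most $Cn^{-k}$.
\begin{enumerate}
\item[\rm(a)] Two regular processes that share their clocks and initial values on $[-n,n]$ agree on $[-n/2,n/2]$ up to time $t$. Here rings must have more than $2n+2$ sites.
\item[\rm(b)] In a regular process, $h_0(t)\le n$, and $Q$ makes at most $n$ steps by time $t$.
\end{enumerate}
The constant is at most a power of $2+\|\rr(\om_0)\|_{k'}$, the norm being taken in the stationary processes involved. The power and $k'$ depend only on $k$.
\end{lm}
\begin{proof}
If $\om_0$ visits a set $B\subset I$ during $[0,t]$, then either $\om_0(t)\in B$ or $\om_0$ jumps from a value in $B$. In a stationary process this has probability at most
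\begin{equation}\label{eq:visit}
\mu^\vr(B)+t\,\Ev^\vr[r_{-1}+r_0;\ \om_0\in B]\le Ct\,\mu^\vr(B)^{1/2}.
\end{equation}
Let $K=n^{1/14}$, and note that $\rr(z)\le\rr(z^-)+\rr(z^+)$ whenever $z^-\le z\le z^+$. Apply \eqref{eq:visit} with $B=\{\rr>K/2\}$, together with Markov's inequality and a union bound. Outside an event of probability $Cn^{-k}$, we find that $\rr(\om_i(s))\le K$ for all $|i|\le n+1$ and $s\le t$.

On this good event, a disagreement can advance by one site only at a clock point with $v\le K$. To reach $[-n/2,n/2]$ it needs a time-ordered sequence of $j=\fl{n/2}-1$ such points at prescribed consecutive sites. This has probability at most $2(Kt)^j/j!$. Likewise, the numbers of steps in (b), up to the first $n+1$, are dominated by Poisson variables of mean $2Kt$. Since $Kt\le n^{13/14}$, both claims follow.
\end{proof}

Run stationary processes on growing rings centered at the origin, with common clocks and initial values. By (a) and the Borel--Cantelli lemma, they are eventually constant on each bounded space-time region. The limit is our process on $\Zb$, and it is stationary. By (a) it is the only stationary process that follows the clocks from the given initial configuration. This uniqueness gives translation covariance and the Markov property. It also identifies our process with the one constructed in \cite{BRSS} and used in \cite{BKS2}.

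Since $\mu^\vr$ charges every point of $I$, the construction works simultaneously for all finite modifications of almost every configuration. Order preservation, \eqref{eq:add} and the time reversal symmetry pass from rings to the limit. Part (b) gives the uniform integrability needed for moments to converge.

\subsection{The identities}

On a ring of $N$ sites, the total number of moves by time $t$ has mean $Nt\Hc(\vr)$. An added particle changes this number, in law, by the displacement of the second class particle. Differentiate in $\vr$ using \eqref{eq:deriv} at each site. This gives \eqref{eq:meanQ} on the ring, and hence on $\Zb$.

The next identity is a particle system analogue of the integration by parts used for central moments in \cite{NS}; see also \cite{EGO}. Let $\Eh_y$ denote expectation with $\muh^\vr$ at site $y$ and $\mu^\vr$ elsewhere.

\begin{lm}
For every polynomial $\vp$ and every $j\ge0$,
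\begin{equation}\label{eq:stein}
\begin{aligned}
\sigma^{-2}\Cov^\vr(\vp(J_0),J_0-J_j)={}&\sum_{-j<y\le0}\Eh_y\bigl[\vp(J_0+1)-\vp(J_0);\ Q_y(t)>x\bigr]\\
&+\sum_{0<y\le j}\Eh_y\bigl[\vp(J_0)-\vp(J_0-1);\ Q_y(t)\le x\bigr].
\end{aligned}
\end{equation}
The identity also holds for $j=\infty$, with $J_j$ omitted on the left.
\end{lm}
\begin{proof}
We have
\[
J_0-J_j=\sum_{x<i\le x+j}\om_i(t)-\sum_{0<y\le j}\om_y(0).
\]
By time reversal, the process $(i,s)\mapsto h_x(t)-h_{x-i}(t-s)$, $0\le s\le t$, has the same law as $h$. This transformation leaves $J_0$ unchanged and turns the first sum into $\sum_{-j<y\le0}\om_y(0)$. It therefore remains to compute $\Cov^\vr(\vp(J_0),\om_y(0))$. By \eqref{eq:deriv} and \eqref{eq:add}, this equals
\[
\sigma^2\,\Eh_y\bigl[\vp\bigl(J_0+\ind\{Q_y(t)>x\}-\ind\{y>0\}\bigr)-\vp(J_0)\bigr],
\]
which proves \eqref{eq:stein}.

The sequence $(J_j)$ is a translation covariant function of independent site variables, so it is mixing. Hence $\Cov^\vr(\vp(J_0),J_j)\to0$ as $j\to\infty$. The sums converge absolutely by Lemma \ref{lm:local}(b) and \eqref{eq:RN}.
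\end{proof}

For $\vp(z)=z$, the right side of \eqref{eq:stein} equals $\Eh^\vr\bigl[j\wedge|Q(t)-x|\bigr]$. Subtracting this from the case $j=\infty$ gives \eqref{eq:cov} for $j\ge0$. Negative $j$ follow by translation invariance.

\begin{thebibliography}{99}

\bibitem{B03} M.~Bal\'azs. Growth fluctuations in a class of deposition models. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 39:639--685, 2003.

\bibitem{BCS} M.~Bal\'azs, E.~Cator and T.~Sepp\"al\"ainen. Cube root fluctuations for the corner growth model associated to the exclusion process. \emph{Electron. J. Probab.} 11:1094--1132, 2006.

\bibitem{BKS1} M.~Bal\'azs, J.~Komj\'athy and T.~Sepp\"al\"ainen. Microscopic concavity and fluctuation bounds in a class of deposition processes. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 48:151--187, 2012.

\bibitem{BKS2} M.~Bal\'azs, J.~Komj\'athy and T.~Sepp\"al\"ainen. Fluctuation bounds in the exponential bricklayers process. arXiv:1107.4752.

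\bibitem{BRSS} M.~Bal\'azs, F.~Rassoul-Agha, T.~Sepp\"al\"ainen and S.~Sethuraman. Existence of the zero range process and a deposition model with superlinear growth rates. \emph{Ann. Probab.} 35:1201--1249, 2007.

\bibitem{BS07} M.~Bal\'azs and T.~Sepp\"al\"ainen. Exact connections between current fluctuations and the second class particle in a class of deposition models. \emph{J. Stat. Phys.} 127:431--455, 2007.

\bibitem{BS10} M.~Bal\'azs and T.~Sepp\"al\"ainen. Order of current variance and diffusivity in the asymmetric simple exclusion process. \emph{Ann. of Math.} 171:1237--1265, 2010.

\bibitem{CG} E.~Cator and P.~Groeneboom. Second class particles and cube root asymptotics for Hammersley's process. \emph{Ann. Probab.} 34:1273--1295, 2006.

\bibitem{CHW} K.~M.~Chandy, U.~Herzog and L.~Woo. Parametric analysis of queuing networks. \emph{IBM J. Res. Develop.} 19:36--42, 1975.

\bibitem{Ef} B.~Efron. Increasing properties of P\'olya frequency functions. \emph{Ann. Math. Statist.} 36:272--279, 1965.

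\bibitem{EGO} E.~Emrah, N.~Georgiou and J.~Ortmann. Coupling derivation of optimal-order central moment bounds in exponential last-passage percolation. arXiv:2204.06613.

\bibitem{FS} P.~L.~Ferrari and H.~Spohn. Scaling limit for the space-time covariance of the stationary totally asymmetric simple exclusion process. \emph{Comm. Math. Phys.} 265:1--44, 2006.

\bibitem{IMS} T.~Imamura, M.~Mucciconi and T.~Sasamoto. Stationary higher spin six vertex model and $q$-Whittaker measure. arXiv:1901.08381.

\bibitem{LNS} B.~Landon, C.~Noack and P.~Sosoe. KPZ-type fluctuation exponents for interacting diffusions in equilibrium. arXiv:2011.12812.

\bibitem{LS} B.~Landon and P.~Sosoe. Tail estimates for the stationary stochastic six vertex model and ASEP. arXiv:2308.16812.

\bibitem{MW} M.~Maxwell and M.~Woodroofe. Central limit theorems for additive functionals of Markov chains. \emph{Ann. Probab.} 28:713--724, 2000.

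\bibitem{NS} C.~Noack and P.~Sosoe. Central moments of the free energy of the stationary O'Connell--Yor polymer. \emph{Ann. Appl. Probab.} 32, 2022.

\bibitem{Pe} V.~V.~Petrov. \emph{Sums of Independent Random Variables}. Springer, 1975.

\bibitem{QV1} J.~Quastel and B.~Valk\'o. $t^{1/3}$ superdiffusivity of finite-range asymmetric exclusion processes on $\Zb$. \emph{Comm. Math. Phys.} 273:379--394, 2007.

\bibitem{QV2} J.~Quastel and B.~Valk\'o. A note on the diffusivity of finite-range asymmetric exclusion processes on $\Zb$. arXiv:0705.2416.

\bibitem{Rio} E.~Rio. Moment inequalities for sums of dependent random variables under projective conditions. \emph{J. Theoret. Probab.} 22:146--163, 2009.

\bibitem{Se} S.~Sethuraman. An equivalence of $H_{-1}$ norms for the simple exclusion process. \emph{Ann. Probab.} 31:35--62, 2003.

\end{thebibliography}
\end{document}
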